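\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\hp}{\hat\pi}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{center}
{\Large\bf A Well-Posed Neumann Problem for Gravity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}
\noindent
The boundary term of Krishnan and Raju makes the gravitational action stationary when the momentum $\pi^{ij}$ conjugate to the boundary metric is held fixed. It leaves open whether $\pi^{ij}$ determines an evolution. We prove that it does, for the full nonlinear vacuum equations, in every dimension $D\ge3$ and with any cosmological constant. The hypothesis is algebraic: $\pi^{ij}$ must be Lorentzian, with the initial corner spacelike and with a null cone that does not meet the light cone. We obtain local existence, uniqueness up to diffeomorphisms fixing the boundary, and continuous dependence. Away from the initial corner, the data obey no differential constraints. Once a boundary tension is allowed, the result covers every strictly null-convex or null-concave boundary. It also covers the spherical cavity in four-dimensional flat space, where conformal boundary conditions are ill-posed. Finally, we show that the condition on the cones cannot be omitted in any $D\ge4$.

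\section{Introduction}

A boundary condition in field theory has two jobs. It should make the action stationary on solutions. Together with initial data, it should also select one solution, which depends continuously on the data. For a scalar field, the Dirichlet and Neumann conditions do both jobs. In a theory with constraints the second does not follow from the first, because some of the field equations restrict what can be prescribed on the boundary.

In gravity, the first job is done for the Dirichlet problem by the Gibbons-Hawking-York term \cite{Y,GH}. Krishnan and Raju \cite{KR} did it for the Neumann problem, by fixing the momentum $\pi^{ij}$ in place of the normal derivative of the metric. Their construction has been extended to Robin conditions and to Lovelock gravity \cite{Robin,KL}. The second job has proved harder. An and Anderson showed that, linearized around a flat boundary, neither the metric nor the extrinsic curvature can be freely prescribed \cite{AA0}. They later proved well-posedness for Dirichlet data under a convexity assumption \cite{AA1}. On the Neumann side, the positive results we know of concern the homogeneous conditions $K_{ij}=0$ and $K_{ij}=\text{const}\cdot h_{ij}$, treated by Fournodavlos and Smulevici \cite{FS1,FS2}. These leave no free function on the boundary.

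In this paper we show that the Neumann problem of \cite{KR} is well-posed for freely prescribed $\pi^{ij}$, under two pointwise conditions.

The apparent obstacle is the momentum constraint $D_i\pi^{ij}=0$, which seems to forbid generic data. But the derivative $D_i$ contains the boundary metric, which is unknown. When $\pi^{ij}$ is Lorentzian, the constraint becomes a wave equation for the labelling of the boundary points. The boundary therefore carries waves of its own, coupled to the gravitational waves in the bulk. Standard energy estimates for this coupled system lose derivatives. We will see that they can be recovered as long as the boundary waves never travel at the speed of light.

\section{Dirichlet problem}

We begin with known material, mainly to fix notation. Let $\M=[0,T]\times\Sigma$, where $\Sigma$ is compact with boundary, and let $t$ be the coordinate on the first factor. The slices of constant $t$ are spacelike. The boundary $\T=[0,T]\times\p\Sigma$ is timelike, of dimension $d=D-1\ge2$. It has outward unit normal $n$, induced metric $h_{ij}$ with derivative $D_i$, and extrinsic curvature $K_{ij}=\frac12(\mathcal L_ng)_{ij}$. We identify $\Sigma$ with $\{t=0\}$ and call $\p\Sigma$ the corner.

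With $\kappa=8\pi G$ and a constant boundary tension $\sigma$, the Dirichlet action is
\begin{equation}
S_D=S_{EH}+\frac1\kappa\int_\T\sqrt{|h|}\,(K-\sigma),\qquad
S_{EH}=\frac1{2\kappa}\int_\M\sqrt{-g}\,(R-2\Lambda).
\end{equation}
For variations supported away from the initial and final slices, $\delta S_D$ is the bulk Einstein term plus $\int_\T\pi^{ij}\delta h_{ij}$, where \cite{BY}
\begin{equation}\label{pi}
\pi^{ij}=\frac{\sqrt{|h|}}{2\kappa}\,\Pi^{ij},\qquad \Pi^{ij}=(K-\sigma)h^{ij}-K^{ij}.
\end{equation}
We will need two properties of this density. It determines $K_{ij}$ algebraically once $h_{ij}$ is known, and its divergence is given by the Codazzi equation:
\begin{align}
K_{ij}&=\frac{\tr\Pi+\sigma}{d-1}\,h_{ij}-\Pi_{ij},\label{Kinv}\\
D_i\pi^{i}{}_{j}&=-\frac{\sqrt{|h|}}{2\kappa}\,R_{\mu j}\,n^\mu .\label{Cod}
\end{align}

\section{Neumann problem}

Following \cite{KR}, subtract $\int_\T\pi^{ij}h_{ij}$ from $S_D$. This gives
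\begin{equation}\label{SN}
S_N=S_{EH}+\frac1{2\kappa}\int_\T\sqrt{|h|}\,\big[(4-D)K+(D-3)\sigma\big],
\end{equation}
whose boundary variation is $-\int_\T h_{ij}\,\delta\pi^{ij}$. At $\sigma=0$ this is the action of \cite{KR}. The associated boundary value problem is
\begin{equation}\label{NP}
R_{\mu\nu}=\frac{2\Lambda}{D-2}\,g_{\mu\nu}\ \text{ in }\M,\qquad \pi^{ij}[g]=\hp^{ij}\ \text{ on }\T,
\end{equation}
where $\hp^{ij}$ is a given symmetric tensor density.

The initial data are the induced metric and extrinsic curvature of $\Sigma$, together with the value of $g_{\mu\nu}$ at the corner. The last item records the initial velocity of the boundary points. All these data are unchanged by diffeomorphisms that fix $\Sigma$ and $\T$ pointwise.

A smooth solution can exist only if the initial and boundary data fit together. We call a smooth field \emph{flat} if it vanishes to infinite order at $t=0$. We call the data \emph{compatible} if some smooth metric $g_0$ induces the initial data and satisfies both equations in (\ref{NP}) up to flat errors. This is the usual necessary condition, consisting of the constraints on $\Sigma$ and the corner conditions of all orders. It involves only the Taylor series of $\hp^{ij}$ at the corner.

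Our hypotheses are the following.
\begin{itemize}
\item[(C1)] One of $\pm\hp^{ij}$ has signature $(-,+,\dots,+)$, and $dt$ is timelike for it.
\item[(C2)] No real covector $\xi\ne0$ on $\T$ is null for both $\hp^{ij}$ and $h^{ij}$.
\end{itemize}
The sign in (C1) may differ between components of $\T$. By (\ref{pi}), condition (C2) says that $K^{ij}\xi_i\xi_j\neq0$ for all null $\xi\neq0$. At the corner, both conditions can be read off from the data.

\begin{theorem}\label{main}
Let $D\ge3$ and let $\Lambda,\sigma$ be real. Take smooth compatible data satisfying (C1) and (C2) at the corner.
\begin{itemize}
\item[(i)] For some $T>0$, the problem (\ref{NP}) has a smooth solution with the given initial data.
\item[(ii)] Any two such solutions are related, near $t=0$, by a diffeomorphism that fixes $\Sigma$ and $\T$ pointwise.
\item[(iii)] The same $T$ works for all compatible pairs that are $C^\infty$-close to $(g_0,\hp)$, and the solution can be chosen to depend continuously on the pair in the $C^\infty$ topology. If $g_0$ is an exact solution obeying (C1) and (C2) for $0\le t\le T_0$, then any $T<T_0$ may be used.
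\end{itemize}
\end{theorem}

This is our main result. In particular, all $d(d+1)/2$ components of $\hp^{ij}$ can be varied independently. The next three sections contain the proof.

\section{Boundary waves}

Choose collar coordinates $(r,x^i)$ with $r=0$ on $\T$, $r>0$ inside, and $\p_r$ normal to $\T$ with respect to $g_0$. Define the gauge vector
\[
V^\mu=g^{\alpha\beta}\big(\Gamma^\mu_{\alpha\beta}[g]-\Gamma^\mu_{\alpha\beta}[g_0]\big).
\]
Imposing $V=0$ will move the points of $\T$, and $\hp$ is not invariant under such a motion. We therefore add an unknown map $\phi:\T\to\T$, close to the identity, and pull back the data:
\begin{equation}
p^{ij}=(\phi^*\hp)^{ij}=\det(\p\phi)\,(\p\phi)^{-1\,i}{}_{A}\,(\p\phi)^{-1\,j}{}_{B}\;\hp^{AB}(\phi).
\end{equation}
The \emph{reduced system} for $(g,\phi)$ is
\begin{align}
R_{\mu\nu}-\frac{2\Lambda}{D-2}\,g_{\mu\nu}-\nabla_{(\mu}V_{\nu)}&=0&&\text{in }\M,\label{r1}\\
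g_{ri}=0,\qquad \pi^{ij}[g]=p^{ij},\qquad V_r&=0&&\text{on }\T,\label{r2}\\
D_ip^{ij}&=0&&\text{on }\T.\label{r3}
\end{align}
By compatibility and (\ref{Cod}), the pair $(g_0,\mathrm{id})$ solves it up to flat errors.

Equation (\ref{r1}) has principal part $-\frac12g^{\alpha\beta}\p_\alpha\p_\beta g_{\mu\nu}$. When $g_{ri}=0$ on $\T$, we have there
\[
K_{ij}=-\tfrac12g_{rr}^{-1/2}\p_rg_{ij},\qquad
V_r=\tfrac12g^{rr}\p_rg_{rr}-\tfrac12h^{ij}\p_rg_{ij}+(\text{terms undifferentiated in }g).
\]
Using (\ref{Kinv}), we can thus write (\ref{r2}) as
\begin{equation}\label{r2b}
g_{ri}=0,\qquad \p_rg_{ij}=f_{ij}(x,g,\phi,\p\phi),\qquad \p_rg_{rr}=f_{rr}(x,g,\phi,\p\phi),
\end{equation}
with smooth functions $f$.

For each $A$, the vector density $p^{ij}\p_j\phi^A$ is the pull-back of $\hp^{BA}$. The divergence of a vector density commutes with pull-back, so (\ref{r3}) is equivalent to
\begin{equation}\label{r3b}
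p^{ij}\big(\p_i\p_j\phi^A-\Gamma^k_{ij}[h]\,\p_k\phi^A\big)=\det(\p\phi)\,(\p_B\hp^{AB})(\phi).
\end{equation}
By (C1), this is a wave equation on $\T$.

Write $g=g_0+u$ and $\phi=\exp Y$, using a fixed $t$-independent Riemannian metric on $\T$. Through the differential of $\exp$, we read (\ref{r3b}) as an equation for the vector field $Y$. Near $\T$, split $u$ into $u'=(u_{ij},u_{rr})$ and $u''=(u_{ri})$. The linearization of (\ref{r1}), (\ref{r2b}), (\ref{r3b}) at any $(g,\phi)$ with $g_{ri}|_\T=0$ has the form
\begin{equation}\label{lin}
\begin{aligned}
\Box u&=L_1u+F&&\text{in }\M,\\
u''=0,\qquad \p_ru'&=L_2Y+L_0u+G&&\text{on }\T,\\
PY&=L_3u+L_4Y+H&&\text{on }\T.
\end{aligned}
\end{equation}
Here $\Box$ and $P$ have scalar principal parts $g^{\mu\nu}\p_\mu\p_\nu$ and $p^{ij}\p_i\p_j$. The operator $L_0$ has order zero, and $L_1,\dots,L_4$ have order one. The operators $L_2,L_3,L_4$ differentiate only along $\T$. We have included sources $F,G,H$.

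Plane waves suggest why (C2) matters. Passing from $Y$ to $u$ and back multiplies a wave by roughly $|\xi|^2/(\xi_n\,p^{ij}\xi_i\xi_j)$, where $\xi_n^2=-h^{ij}\xi_i\xi_j$. Under (C2), the two factors in the denominator are never small together. We now prove the corresponding estimate.

\section{Linear estimates}

In this section $t$ ranges over $\mathbb R$, and all coefficients are smooth and independent of $t$ for large $|t|$. We assume that $g_{ri}=0$ on $\T$ and that $p,h$ satisfy (C1) and (C2). The fields $u,Y$ may be sections of any vector bundles, with $u=(u',u'')$ near $\T$. Derivatives are taken with fixed connections that respect this splitting and do not depend on $r$ in the collar. Let $Q$ be the operator on $\T$ with principal part $h^{ij}\p_i\p_j$.

For $\lambda\ge1$ put
\[
\|u\|_m^2=\sum_{j\le m}\lambda^{2(m-j)}\int_\M e^{-2\lambda t}|\p^ju|^2,
\]
and let $|\cdot|_m$ be the same norm on $\T$. Let $|G|_{m+1/2}$ be the infimum of $\|\tilde G\|_{m+1}$ over all extensions $\tilde G$ of $G$. The symbol $\lesssim$ hides constants independent of $\lambda$. The trace inequality, and extension with a cutoff at $r\sim1/\lambda$, give
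\begin{equation}\label{tr}
\lambda\|u\|_m\le\|u\|_{m+1},\qquad
\lambda^{1/2}|G|_m\lesssim|G|_{m+1/2}\lesssim\lambda^{-1/2}|G|_{m+1}.
\end{equation}

For fields vanishing in the past and $\lambda$ large, we have four estimates:
\begin{align}
\lambda|Y|_{m+1}&\lesssim|PY|_m,\label{eW}\\
\lambda\|w\|_{m+1}+\lambda^{1/2}|\p_rw|_m&\lesssim\|\Box w\|_m+\lambda^{1/2}|w|_{m+1},\label{eD}\\
\lambda\|v\|_{m+1}&\lesssim\|\Box v\|_m+|\p_rv|_{m+1/2},\label{eN}\\
|Y|_{m+2}&\lesssim|PY|_m+|QY|_m.\label{eE}
\end{align}
The first two are the classical energy estimates for the Cauchy and Dirichlet problems \cite[\S\S23.2, 24.1]{Hor}.

For (\ref{eN}), use the multiplier $e^{-2\lambda t}Xv$, with $X$ timelike and tangent to $\T$. This bounds $\lambda\|v\|_1^2$ by $\|\Box v\|_0\|v\|_1$ and a boundary term $\int_\T e^{-2\lambda t}a\,G\,Xv$, where $G=\p_rv$ and $a$ is smooth. Write the boundary term as the bulk integral of an $r$-derivative, using an extension $\tilde G$. In the term containing $X\p_rv$, integrate $X$ by parts. The result is $\lesssim\|\tilde G\|_1\|v\|_1$, which proves the case $m=0$. For $m>0$, commute with tangential derivatives and recover the normal ones from the equation.

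Estimate (\ref{eE}) is the only place where (C2) enters. After conjugation by $e^{-\lambda t}$, the symbols of $P$ and $Q$ are, up to sign, $p(\zeta,\zeta)$ and $h(\zeta,\zeta)$ with $\zeta=\xi-i\lambda\,dt$. For $\lambda>0$ the second is nonzero, since $dt$ is timelike. For $\lambda=0$ and $\xi\ne0$ they do not both vanish, by (C2). Homogeneity and compactness give
\begin{equation}\label{symb}
|p(\zeta,\zeta)|+|h(\zeta,\zeta)|\ge c\,(|\xi|^2+\lambda^2).
\end{equation}
Plancherel's theorem now gives (\ref{eE}) for frozen coefficients. A partition of unity gives the general case, with lower-order errors absorbed for large $\lambda$.

\begin{proposition}\label{prop}
For smooth sources with compact support in $t\ge0$, the system (\ref{lin}) has a smooth solution vanishing for $t\le0$. For each $m\ge0$ and all large $\lambda$,
\begin{equation}\label{est}
\lambda\big(\|u\|_{m+3}+|Y|_{m+3}\big)\lesssim\|F\|_{m+2}+|G|_{m+5/2}+|H|_{m+2}.
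\end{equation}
A smooth solution on $t\le T$ that vanishes for $t\le0$ is determined by the sources on $t\le T$. The same statements hold when $Y$ and its equation are absent.
\end{proposition}

\begin{proof}
We write the estimates for $m=0$. For general $m$, raise every index by $m$. Define
\[
U(u)=\lambda\|u\|_3+\lambda^{1/2}|Qu|_1,\qquad W(Y)=\lambda^{1/2}|Y|_3+|PY|_{3/2}.
\]
First set all the $L$'s to zero. The system then decouples into Cauchy, Dirichlet and Neumann problems for wave equations. These have unique smooth solutions vanishing in the past \cite{Hor,Ik}.

\emph{Step 1: the bulk.} We claim that
\begin{equation}\label{s1}
U(u)\lesssim\|F\|_2+\lambda^{1/2}|G|_2+|PG|_{1/2}.
\end{equation}
Put $E=\|F\|_2+\|u\|_3$. Let $\chi(r)$ equal $1$ near $\T$ and be supported in a thin collar. The fields $(1-\chi)u$ and $\chi u''$ vanish on $\T$. By (\ref{eD}), they contribute $\lesssim E$ to $U$.

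The field $w=\chi\p_ru'$ has \emph{Dirichlet} data $G$, and $\|\Box w\|_1\lesssim E$. Hence (\ref{eD}) gives
\begin{equation}\label{w}
\lambda\|w\|_2+\lambda^{1/2}|\p_rw|_1\lesssim E+\lambda^{1/2}|G|_2 .
\end{equation}
Extend $P$ into the collar independently of $r$. The field $v=\chi Pu'$ has Neumann data $PG$. Since $[\Box,\chi P]$ has order three, $\|\Box v\|_0\lesssim E$. Hence (\ref{eN}) gives
\begin{equation}\label{v}
\lambda\|v\|_1\lesssim E+|PG|_{1/2}.
\end{equation}
Let $Q_r=g^{ij}\p_i\p_j$ act along the surfaces of constant $r$. The wave equation reads
\begin{equation}\label{Qr}
Q_r(\chi u')=\chi F-(g^{rr}\p_r+2g^{ri}\p_i)w+(\text{first order in }u).
\end{equation}
Restricting to $\T$, where $g^{ri}=0$, and using (\ref{tr}) and (\ref{w}), we get
\[
\lambda^{1/2}|Qu'|_1\lesssim E+\lambda^{1/2}|G|_2.
\]
By continuity, (\ref{symb}) holds for the pair $P,Q_r$ on each surface of constant $r$ in the collar. Apply (\ref{eE}) on these surfaces and integrate over $r$. Together with (\ref{Qr}), this controls all tangential derivatives of $\chi u'$ up to order three. Derivatives containing $\p_r$ are controlled by $w$. Thus
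\[
\|\chi u'\|_3\lesssim\|v\|_1+\|w\|_2+\lambda^{-1}E .
\]
Insert (\ref{w}) and (\ref{v}), and absorb the term $\|u\|_3$ in $E$ by taking $\lambda$ large. This proves (\ref{s1}).

\emph{Step 2: the boundary.} We have $P(QY)=QH+[P,Q]Y$, and the commutator has order three. So (\ref{eW}) gives $\lambda|QY|_1\lesssim|QH|_0+|Y|_3$. By (\ref{eE}), $|Y|_3\lesssim|H|_1+|QY|_1$. Combining these and using (\ref{tr}),
\begin{equation}\label{s2}
W(Y)\lesssim\lambda^{-1/2}|QH|_0+|H|_{3/2}.
\end{equation}

\emph{Step 3: the coupling.} Given $(u,Y)$, let $(\tilde u,\tilde Y)$ solve the decoupled problem with sources
\[
(L_1u,\ L_2Y+L_0u,\ L_3u+L_4Y).
\]
Since $P$ and $Q$ have scalar principal parts, $[P,L_2]$ and $[Q,L_3]$ have order two. With (\ref{tr}), this gives
\begin{align*}
\|L_1u\|_2+\lambda^{1/2}|L_0u|_2+|PL_0u|_{1/2}&\lesssim\|u\|_3\le\lambda^{-1}U(u),\\
\lambda^{1/2}|L_2Y|_2+|PL_2Y|_{1/2}&\lesssim\lambda^{1/2}|Y|_3+|PY|_{3/2}=W(Y),\\
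\lambda^{-1/2}|QL_3u|_0+|L_3u|_{3/2}&\lesssim\lambda^{-1/2}|Qu|_1+\|u\|_3\lesssim\lambda^{-1}U(u),\\
\lambda^{-1/2}|QL_4Y|_0+|L_4Y|_{3/2}&\lesssim\lambda^{-1/2}|Y|_3\le\lambda^{-1}W(Y).
\end{align*}
Therefore $U(\tilde u)\lesssim\lambda^{-1}U(u)+W(Y)$ and $W(\tilde Y)\lesssim\lambda^{-1}\big(U(u)+W(Y)\big)$. In the norm $N=U+\lambda^{1/2}W$, the map $(u,Y)\mapsto(\tilde u,\tilde Y)$ has size $\lesssim\lambda^{-1/2}$. It is a contraction for large $\lambda$.

By (\ref{s1}) and (\ref{s2}), the decoupled solution with sources $F,G,H$ has $N\lesssim\|F\|_2+|G|_{5/2}+|H|_2$. Iteration therefore converges to a solution of (\ref{lin}), and every solution with finite $N$ obeys (\ref{est}). The iterates do not depend on $m$ or $\lambda$, so the limit is smooth.

Finally, suppose a solution on $t\le T$ has zero sources. Extend it smoothly with compact support, keeping $u''=0$ on $\T$. The sources of the extension vanish for $t\le T$. Letting $\lambda\to\infty$ in (\ref{est}) shows that the solution vanishes there too.
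\end{proof}

We also need to know how the estimate depends on the coefficients, which we denote collectively by $a$. The proof for $m=0$ uses only finitely many of their derivatives. Its constants are therefore uniform when $a$ ranges over a small $C^{k_0}$ neighbourhood of fixed coefficients, for some fixed $k_0$. We let $a$ vary only on a bounded time interval, so the range of $\lambda$ in which the norms of the solution are finite does not vary.

Apply the $m=0$ estimate to derivatives of $(u,Y)$ of order at most $m$, taken along vector fields tangent to $\T$ that commute with $\p_r$ in the collar. Recover the remaining normal derivatives from the wave equation. In the norms on the right of (\ref{est}), each commutator term is bounded by products
\[
\|a\|_{C^j}\big(\|u\|_l+|Y|_l\big),\qquad j\ge1,\quad j+l\le m+4 .
\]
Interpolate between $(j,l)=(1,m+3)$ and $(m+4,0)$. The terms of the first kind are absorbed by the left side of (\ref{est}), for a $\lambda$ depending only on $m$ and the neighbourhood. Those of the second kind are controlled by the $m=0$ estimate. For this $\lambda$ we obtain
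\begin{equation}\label{tame}
\begin{split}
\|u\|_{m+3}+|Y|_{m+3}\le C_m\Big[&\|F\|_{m+2}+|G|_{m+5/2}+|H|_{m+2}\\
&+\|a\|_{C^{m+4}}\big(\|F\|_2+|G|_{5/2}+|H|_2\big)\Big].
\end{split}
\end{equation}
On a bounded time interval the weights are harmless, so this is a tame estimate in the sense of \cite{Ham}.

\section{Existence and uniqueness}

We use the Nash-Moser theorem in the following form \cite[Theorems II.3.1.1 and III.1.1.1]{Ham}. Suppose a smooth tame map between tame Fr\'echet spaces has an invertible derivative throughout an open set, and the family of inverses is continuous and tame. Then the map is locally invertible there, with smooth tame inverse.

\paragraph{Solving the reduced system.}
Conditions (C1) and (C2) are open, so they hold for $(g_0,\hp)$ on a short time interval. Replace $t$ by $\theta(t)$ in the components of $g_0$ and $\hp$, where $\theta$ takes values in that interval, equals $t$ on a smaller interval $[0,T_1]$, and is constant for large $|t|$. The conditions are pointwise, so they now hold for all $t$. Fix $T_2$ in the late region where the coefficients are independent of $t$.

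Let $\mathcal X$ be the space of smooth flat pairs $(u,Y)$ on $0\le t\le T_2$ with $u''|_\T=0$. Let $\mathcal Z$ be the space of smooth flat triples $(F,G,H)$. Both are tame: by Seeley extension, they are tame direct summands of spaces of smooth sections over closed manifolds. Let $\Psi(u,Y)$ be the residual of (\ref{r1}), (\ref{r2b}), (\ref{r3b}). This is a nonlinear differential operator, hence smooth and tame. It maps a neighbourhood of zero in $\mathcal X$ into $\mathcal Z$, because $\Psi(0)$ is flat.

To invert $D\Psi$ at a point near zero, extend that point and the sources by zero to $t<0$, and by Seeley extension with a cutoff to $t>T_2$. Proposition \ref{prop} gives a unique inverse, and (\ref{tame}) shows that it is tame. Continuity in the base point follows from (\ref{tame}) and the identity $A^{-1}-B^{-1}=A^{-1}(B-A)B^{-1}$. Thus $\Psi$ is invertible near zero.

Let $\beta(t)$ be a cutoff equal to $1$ for $t\le T$ and to $0$ for $t\ge2T$, obtained by rescaling a fixed function. Since $\Psi(0)$ is flat, $\beta\Psi(0)\to0$ in $C^\infty$ as $T\to0$. For small $T$ we can therefore solve
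\begin{equation}\label{cut}
\Psi(u,Y)-\Psi(0)=-\beta\,\Psi(0).
\end{equation}
The result solves the reduced system for $t\le T$.

\paragraph{Recovering Einstein's equations.}
The Bianchi identity applied to (\ref{r1}) gives
\[
\nabla^\mu\nabla_\mu V_\nu+R_\nu{}^\mu V_\mu=0.
\]
On $\T$ we have $n\cdot V=0$. Also $D_i\pi^{ij}=D_ip^{ij}=0$, so $R_{\mu i}n^\mu=0$ by (\ref{Cod}). The mixed components of (\ref{r1}) then give
\begin{equation}\label{Vbc}
n^\mu\nabla_\mu V_i=K_i{}^jV_j .
\end{equation}
So $V$ solves a homogeneous system of the form (\ref{lin}), without $Y$. It is flat because $u$ is. By Proposition \ref{prop}, $V=0$.

Hence $g$ solves Einstein's equations, with $\pi[g]=\phi^*\hp$. Extend $\phi$ to a diffeomorphism $\Phi$ of the bulk that differs from the identity by a flat term. Then $\Phi_*g$ solves (\ref{NP}) with the given initial data, after a slight decrease of $T$. This proves (i).

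\paragraph{Continuous dependence.}
Regard the pair $b=(g_0,\hp)$ as a parameter. The collar can be adapted to $g_0$ by a change $x^i\mapsto x^i+r\nu^i(x)$, with $\nu$ algebraic in $g_0|_\T$. A bundle automorphism, also algebraic in $g_0|_\T$, identifies the corresponding spaces $\mathcal X$ and $\mathcal Z$. These operations are tame. The map
\[
(b,u,Y)\mapsto\big(b,\ \Psi_b(u,Y)-\Psi_b(0)\big)
\]
has a triangular derivative, so it too is locally invertible. For compatible $b$, the right side of (\ref{cut}) is flat and depends continuously on $b$. This gives the first claim in (iii).

If $g_0$ is exact up to $T_0$, take $T<T_1<T_0$. Choose $\beta$ equal to $1$ slightly beyond $T$ and to $0$ for $t\ge T_1$. The right side of (\ref{cut}) then vanishes at the base point, so it is small nearby. This gives the second claim.

\paragraph{Uniqueness.}
Let $g_1,g_2$ be solutions with the same data, extended smoothly past the boundary. We first match their Taylor series at $t=0$.

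In Gaussian coordinates based on $\Sigma$, Einstein's equations determine these series from the Cauchy data. So there is a local diffeomorphism $\Theta$, equal to the identity on $\Sigma$, with $\Theta^*g_1-g_2$ flat. Since $g_1=g_2$ at the corner, $d\Theta$ is the identity there.

Consider two embeddings $X$ of $\T$ into the spacetime with metric $g_1$: the inclusion, and $\Theta|_\T$. Both have momentum $\hp$, up to flat errors. Contract the Gauss formula with $\hp^{ij}$ and use $D_i\hp^{ij}=0$. Again up to flat errors, both embeddings satisfy
\begin{equation}
\p_i(\hp^{ij}\p_jX^\mu)+\hp^{ij}\,\Gamma^\mu_{\alpha\beta}(X)\,\p_iX^\alpha\p_jX^\beta=-\hp^{ij}K_{ij}\,n^\mu .
\end{equation}
By (\ref{Kinv}), the right side is a function of $x$, $X$ and $\p X$. Since $\hp^{tt}\neq0$, this equation determines the Taylor series of $X$ from $X$ and $\p_tX$ at the corner. These agree for the two embeddings, so $\Theta|_\T$ differs from the inclusion by a flat term.

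After a flat correction, $\Theta$ therefore fixes $\T$ pointwise. Replacing $g_2$ by $\Theta_*g_2$, we may assume that $g_2-g_1$ is flat. A further flat correction, fixing $\T$, makes their normals to $\T$ parallel.

Now take $g_0=g_1$. We look for a wave map $\Phi:(\M,g_2)\to(\M,g_1)$ that preserves $\T$ and its normal direction. Write $\Phi=\exp Z$, using a Riemannian metric that is a product in the collar. Then $Z$ must solve a semilinear wave system with $Z^r=0$ and $\p_rZ^i=0$ on $\T$. The field $Z=0$ solves it up to flat errors. The argument leading to (\ref{cut}), with no boundary field, gives a flat solution for a short time.

The pair $(\Phi_*g_2,\ \Phi^{-1}|_\T)$ solves the reduced system, and so does $(g_1,\mathrm{id})$. Their difference is flat. By the mean value theorem it solves a homogeneous system of the form (\ref{lin}), with the principal parts of $(g_1,\mathrm{id})$. By Proposition \ref{prop} it vanishes. Hence $\Phi|_\T=\mathrm{id}$ and $g_2=\Phi^*g_1$. This proves (ii) and completes the proof of Theorem \ref{main}.\qed

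\section{Cavities}

Condition (C2) does not involve $\sigma$. For large $|\sigma|$ the tensor $-\Pi^{ij}/\sigma$ is close to $h^{ij}$, so (C1) holds automatically. Theorem \ref{main} therefore has the following consequence. \emph{Near any vacuum solution whose boundary has $K^{ij}\xi_i\xi_j\ne0$ for all null $\xi\neq0$, the action (\ref{SN}) defines a well-posed evolution for every sufficiently large $|\sigma|$.}

In familiar examples no tension is needed. Take $ds^2=-f\,dt^2+d\rho^2/f+\rho^2d\Omega_{D-2}^2$, with an outer wall at constant $\rho$. Then
\begin{equation}
\Pi^t{}_t=(D-2)\frac{\sqrt f}{\rho}-\sigma,\qquad
\Pi^\theta{}_\theta=\frac{f'}{2\sqrt f}+(D-3)\frac{\sqrt f}{\rho}-\sigma .
\end{equation}
The boundary waves have squared speed $c^2=\Pi^\theta{}_\theta/\Pi^t{}_t$. Conditions (C1) and (C2) say that $0<c^2<\infty$ and $c^2\ne1$. The second fails exactly at a photon sphere, where $(f/\rho^2)'=0$.

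For $\sigma=0$, the theorem thus applies to the following backgrounds and all nearby data.
\begin{itemize}
\item A spherical cavity in flat space with $D\ge4$. Here $c^2=(D-3)/(D-2)$.
\item A spherical cavity of any radius in global AdS with $D\ge3$.
\item The region between two spherical walls outside a Schwarzschild horizon, provided neither is at the photon sphere. At the inner wall, $\Pi$ only changes its overall sign.
\end{itemize}
In $D=4$, these are statements about the Einstein-Hilbert action with no boundary term.

In AdS of radius $\ell$, the choice $\sigma=(D-2)/\ell$ is the leading counterterm of \cite{BK}. With $y=\ell\sqrt f/\rho>1$, one finds
\[
\ell\,\Pi^t{}_t=(D-2)(y-1),\qquad \ell\,\Pi^\theta{}_\theta=(y-1)\big(D-3-y^{-1}\big).
\]
For $D\ge4$, this subtracted stress tensor can therefore also be prescribed at any finite radius.

\section{Crossing cones}

We now show that (C2) cannot simply be dropped. Set $\Lambda=\sigma=0$ and $D\ge4$, and take the vacuum metric
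\begin{equation}\label{Kas}
ds^2=d\rho^2-\rho^{2\alpha_0}dt^2+\sum_{a=1}^{d-1}\rho^{2\alpha_a}dx_a^2,\qquad
(\alpha_0,\alpha_1,\alpha_2)=\big(\tfrac37,\tfrac67,-\tfrac27\big),
\end{equation}
on $1\le\rho\le2$, with the remaining $\alpha_a$ equal to zero. Put $e_1=\sqrt{5/8}$ and $e_2=\sqrt{3/8}$. Make all the $x_a$ periodic, with $x_1,x_2$ of periods $2\pi/e_1,2\pi/e_2$.

We have $\Pi^i{}_j=-\mathrm{diag}(1-\alpha_i)$ at $\rho=1$ and $\Pi^i{}_j=\frac12\mathrm{diag}(1-\alpha_i)$ at $\rho=2$. So (C1) holds on both walls. But $\xi_0=(-1,e_1,e_2,0,\dots)$ is null for both $h$ and $\Pi$ at $\rho=1$.

\begin{theorem}\label{ill}
For all large integers $k$, the linearization of (\ref{NP}) at (\ref{Kas}) has a solution with $\delta\pi^{ij}=0$, proportional to $e^{-i\omega t+ik(e_1x_1+e_2x_2)}$, with
\begin{equation}\label{rate}
\operatorname{Im}\omega=\frac{\sqrt3}{4}\left(\frac{15(D-3)}{7(D-2)}\right)^{2/3}k^{1/3}\,\big(1+o(1)\big).
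\end{equation}
At any $t>0$, no Sobolev norm of the initial data bounds $\delta h_{ij}$ uniformly on these solutions.
\end{theorem}

\begin{proof}
We solve the linearized reduced system for a metric perturbation $\gamma$ and a field $Y$. The wave covector is $\xi=(-\omega,ke_1,ke_2,0,\dots)$. Set
\[
\omega^2=k^2-\mu^2,\qquad \mu=k^{2/3}z,\qquad
z_*=\Big(\frac{15(D-3)}{7(D-2)}\Big)^{1/3}e^{-i\pi/3},
\]
with $\omega$ near $k$ and $z$ in a small disc about $z_*$. All error terms below are holomorphic in $z$ and uniform on this disc.

\emph{The walls.} On either wall put $v^i=\Pi^{ij}\xi_j$ and
\[
\tau^{ij}(Y)=(\xi\cdot Y)\Pi^{ij}-v^iY^j-v^jY^i,\qquad \bar\tau=\tau-\frac{\tr\tau}{d-1}\,h .
\]
Then $\delta p=\mathcal L_Y\hp=i\sqrt{|h|}\,\tau(Y)/2\kappa$. By (\ref{Kinv}), the linearizations of (\ref{r2}) and (\ref{r3}) give
\begin{align}
\p_n\gamma_{ij}&=-2i\,\bar\tau_{ij}(Y)+O(1)\gamma,\label{k1}\\
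\Pi(\xi,\xi)\;Y'\!\cdot Y&=\tfrac i2\,\tau^{ij}(Y')\,\gamma_{ij}\quad\text{for all vectors }Y'.\label{k2}
\end{align}
In addition $\gamma_{\rho i}=0$ and $\p_n\gamma_{\rho\rho}=O(k)Y+O(1)\gamma$.

At $\rho=1$ we have $\Pi(\xi,\xi)=-\frac47\mu^2$. At $\rho=2$, $\Pi(\xi,\xi)/k^2$ tends to a positive multiple of $5\cdot2^{-6/7}+27\cdot2^{10/7}-32$, which is not zero. There (\ref{k2}) gives $Y=O(1/k)\gamma$. Eliminating $Y$ at $\rho=2$ leaves Dirichlet and Robin conditions with bounded coefficients.

\emph{The bulk.} The wave equation is
\[
-\gamma''+\rho^{-6/7}\big(\mu^2+k^2q(\rho)\big)\gamma=O(1)\gamma'+O(k)\gamma,\qquad
q=\tfrac58\rho^{-6/7}+\tfrac38\rho^{10/7}-1 .
\]
The function $q$ is convex with $q(1)=q'(1)=0$, so $0\le q\le C(\rho-1)^2$. In the variable $s=k^{2/3}(\rho-1)$ the equation becomes
\begin{equation}\label{ode}
-\p_s^2\gamma+\rho^{-6/7}\big(z^2+k^{2/3}q\big)\gamma=O(k^{-2/3})\p_s\gamma+O(k^{-1/3})\gamma ,
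\end{equation}
and the Robin coefficients are $O(k^{-2/3})$.

Both $e^{i\pi/3}$ and $e^{i\pi/3}z^2$ have positive real part. So $e^{i\pi/3}$ times the sesquilinear form of (\ref{ode}) is coercive on $H^1(ds)$, uniformly for large $k$. By the Lax-Milgram lemma, each $Y$ at $\rho=1$ determines a unique $\gamma$, holomorphic in $z$.

Since $k^{2/3}q=O(k^{-2/3}s^2)$, a cut-off multiple of $e^{-zs}$ solves the problem up to a relative error $O(k^{-1/3})$. Coercivity then gives
\begin{equation}\label{DN}
\gamma_{ij}\big|_{\rho=1}=-\frac{2i}{\mu}\Big(\bar\tau_{ij}(Y)+O(k^{2/3})Y\Big).
\end{equation}

\emph{The frequency.} Define a matrix $A$ by $Y'\!\cdot AY=\tau(Y')\cdot\bar\tau(Y)$, evaluated at $\rho=1$ and $\xi=\xi_0$. Substituting (\ref{DN}) into (\ref{k2}) gives
\begin{equation}\label{disp}
\big(\tfrac47z^3+A+o(1)\big)Y=0 .
\end{equation}
At $\xi=\xi_0$ we have $\xi\cdot v=0$, $\xi_i\tau^{ij}=0$ and $v\cdot v=15/49$. Hence the $h$-symmetric matrix $A$ annihilates the vector $\xi^i$ and takes values in $\xi^\perp$. For $Y,Y'\in\xi^\perp$,
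\[
Y'\!\cdot AY=2(v\cdot v)(Y\cdot Y')+\Big(2-\frac4{d-1}\Big)(v\cdot Y)(v\cdot Y').
\]
So $v$ is an eigenvector of the map induced on $\xi^\perp/\xi$, with eigenvalue
\[
\frac{4(d-2)}{d-1}\,v\cdot v=-\tfrac47z_*^3 .
\]
By Hurwitz's theorem, the determinant in (\ref{disp}) has a zero $z=z_*+o(1)$. Expanding $\omega=\sqrt{k^2-\mu^2}$ gives (\ref{rate}).

\emph{The physical perturbation.} The linearized $V$ solves an equation of the form (\ref{ode}), with the homogeneous conditions $n\cdot V=0$ and (\ref{Vbc}). It vanishes by coercivity. Extend $Y$ into the bulk as a vector field tangent to the walls. Then $\gamma-\mathcal L_Yg$ solves the linearized Einstein equations with $\delta\pi^{ij}=0$.

Normalize the components of $Y$ at $\rho=1$ to have unit Euclidean length. At $t=0$ on that wall, $\gamma=O(k^{1/3})$, while $\mathcal L_Yh$ has size at least $ck$. So $\delta h$, which is invariant under diffeomorphisms fixing $\T$, has size at least $c'k\,e^{t\operatorname{Im}\omega}$. By (\ref{ode}), every Sobolev norm of the initial data is bounded by a power of $k$.
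\end{proof}

\section{Discussion}

The closest result to Theorem \ref{main} is the Dirichlet theorem of An and Anderson \cite{AA1}. It also assumes a Lorentzian Brown-York tensor and also uses the Nash-Moser theorem. The Euclidean version of that assumption appears in \cite{An,W}. In the Dirichlet problem it is a condition on the solution, whereas (C1) is a condition on the prescribed data.

Our theorem is consistent with the negative result of \cite{AA0}, since a flat wall in flat space violates (C2). It complements \cite{FS1,FS2}, which in our notation treat the degenerate case $\hp=0$. The formulations of \cite{FN,KRSW} are well-posed with boundary data that depend on gauge choices. Other geometric data are studied in \cite{AA2,SAL,AAG}.

Several ingredients come from earlier work. Harmonic gauge with Dirichlet conditions on $g_{ri}$ and Neumann conditions on the other components was used in \cite{SW}. A gauge map was included among the unknowns in \cite{AAw}. The link between a divergence-free tensor and a harmonic map is familiar in Riemannian geometry \cite{CH}, and the cutoff in (\ref{cut}) follows \cite{Ham2}. What we add is the reduction of the Neumann problem to the coupled system (\ref{lin}), and the estimate for it based on the separation of the two cones.

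Growth at a rate proportional to the cube root of the wavenumber is known for conformal boundary conditions. Growing modes were found in \cite{AGM}, and \cite{LRSW} showed that they make the linearized problem ill-posed in a flat spherical cavity. In that same cavity the Neumann problem is well-posed, even nonlinearly. Theorem \ref{ill} shows that the same kind of growth can appear for Neumann data once the cones cross.

Our results are local in time and are stated for smooth data. They do not exclude instabilities whose growth rate is bounded. We have also not shown that every failure of (C1) or (C2) is fatal. In particular, the instability of Theorem \ref{ill} lives on a wall with negative Brown-York surface tension and pressure signs, $\Pi^i{}_j<0$. Whether cones may cross harmlessly when $\Pi^i{}_j>0$ remains open.

\end{document}
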